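\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\price}{price}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\title{{\sc Linear arrangement} without the $\log\log n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give randomized polynomial-time algorithms for {\sc minimum linear arrangement} with ratio $O(\sqrt{\log n})$ on general graphs and $O(1)$ on planar graphs. They improve the bounds $O(\sqrt{\log n}\log\log n)$ from 2006 and $O(\log\log n)$ from 1998. Both come from one reduction, which turns an $\alpha$-approximation for {\sc directed sparsest cut} into an $O(\alpha)$-approximation for linear arrangement.

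The reduction also gives $O(\sqrt{\log n})$-approximations for interval completion and for storage-time product with unit-time tasks.

For graphs excluding a fixed minor, a second algorithm finds a $(1+\eps)$-approximate arrangement in quasi-polynomial time.
\end{abstract}

\section{Introduction}

In {\sc minimum linear arrangement} (MLA) we must number the vertices of an edge-weighted graph from $1$ to $n$ so as to minimize the total weighted length of the edges. It was one of the first applications of {\sc sparsest cut}: recursing on $\alpha$-approximate cuts gives ratio $O(\alpha\log n)$~\cite{LR}. Spreading metrics~\cite{ENRS} removed most of the extra logarithm. Rao and Richa~\cite{RR} obtained $O(\log n)$ in general, and $O(\log\log n)$ for planar and minor-free graphs. Building on Arora, Rao and Vazirani~\cite{ARV}, Charikar et al.~\cite{CHKR} and Feige and Lee~\cite{FL} reached $O(\sqrt{\log n}\log\log n)$. Thus in both general and planar graphs the ratio exceeds that of {\sc sparsest cut} by a factor $\log\log n$. We know of no later improvement in either setting.

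The difficulty is already visible on a path. The recursion pays at each of its $\log n$ levels, because it does not know which end of a piece should face the next piece. On a complete binary tree, however, the optimum really does pay at every level. An algorithm has to cope with both situations at every scale.

This paper removes the $\log\log n$ factor. We start from an idea of Arora, Ge and Sinop~\cite{AGS}: \emph{either some small sets are cheap to cut off, or a few guesses reveal the optimum cut, and a flow computation can exploit the guess}. For {\sc sparsest cut} the first alternative is a failure, which they exclude by assuming that small sets expand. For arrangements both alternatives turn out to be useful, so we need no assumption.

We break the graph into small expanders and ask whether each can send a substantial flow to the rest of the graph. Suppose many cannot, or many are scattered in the optimal order. Then separating them lowers the optimum by enough to pay for the cuts. Otherwise a random piece has a constant chance of lying near the start of the optimal order. Its flow then runs mostly from left to right, and passing to the residual graph lowers the optimum. We try both options and keep the better result. The recursion remains polynomial because the subproblems are smaller by a constant factor.

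\paragraph{Comparison with existing work.}
The algorithms of~\cite{ENRS,RR,CHKR,FL} round a relaxation of MLA. Ours uses a cut algorithm as a black box and is compared directly with the optimum. Charikar and Chatziafratis~\cite{CC} analysed recursive sparsest cut for hierarchical clustering in a similar spirit, but that objective has no orientations to get wrong. Our flow network is of the kind introduced by Andersen and Lang~\cite{AL} and used in~\cite{AGS}. Subtracting a flow from the weights can be seen as a local-ratio step~\cite{BE}. On the negative side, a recent preprint of Bonnet~\cite{Bon} shows that every constant ratio is NP-hard for MLA on general graphs.

\paragraph{Planar and minor-free graphs.}
Residual graphs are directed, but they keep the underlying graph. In planar graphs the method of Park and Phillips~\cite{PP} finds directed sparsest cuts exactly, so our ratio becomes a constant. We have not tried to optimize this constant, and it is very large. If quasi-polynomial time is allowed, Section~\ref{sec:scheme} brings the ratio for MLA down to $1+\eps$ on every proper minor-closed class. That section is independent of Sections~\ref{sec:main} and~\ref{sec:planar}.

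\section{Preliminaries and Background}

\subsection{Arrangements and Directed Expansion}

We work with a directed form of the problem. Let $G=(V,E)$ have $n$ vertices and a weight $w(u,v)\ge0$ on each of the two orientations of each edge. Other pairs have weight $0$. Write $w(A,B)=\sum_{u\in A,v\in B}w(u,v)$. An \emph{order} of $X\subseteq V$ is a bijection $\pi:X\to\{1,\dots,|X|\}$. If $X_t$ denotes its first $t$ vertices, its cost is
\[
\cost_w(\pi)=\sum_{u,v\in X}w(u,v)\max\{0,\pi(v)-\pi(u)\}=\sum_t w(X_t,X\setminus X_t).
\]
Let $\opt_w(X)$ be the least cost of an order of $X$. MLA is the case of symmetric $w$.

For $|X|\ge2$, the \emph{expansion} of $X$ is
\[
\Phi_w(X)=\min_{\emptyset\ne S\subsetneq X}\frac{w(S,X\setminus S)}{\min\{|S|,|X\setminus S|\}}.
\]
An \emph{$\alpha$-oracle} for $G$ takes any such $w$ and $X$, and returns a set $S$ whose ratio is at most $\alpha\Phi_w(X)$. We take $\alpha$ to be a positive integer.

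\begin{theorem}[\cite{ACMM}; see also \cite{AK}]\label{thm:acmm}
For every graph, an $O(\sqrt{\log n})$-oracle can be implemented in randomized polynomial time, with high probability of success.
\end{theorem}

\subsection{Splitting an Instance and Pushing a Flow}

A \emph{flow} in $X$ with supplies $s\ge0$ and demands $d\ge0$ is a function $0\le g\le w$ on the arcs inside $X$ whose net outflow at each $v$ is $s(v)-d(v)$. Its \emph{residual weights} are
\[
w'(u,v)=w(u,v)-g(u,v)+g(v,u).
\]
These are again nonnegative weights on $G$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] An order of $S$ followed by an order of $X\setminus S$ costs at most the sum of their costs plus $|X|\,w(S,X\setminus S)$.
\item[(b)] Identify $X$ with $\{1,\dots,|X|\}$ by an optimal order, and let $\mathcal P$ be a partition of $X$. Let $\sigma_t$ be the weight of the arcs $(u,v)$ with $u\le t<v$ that do not have both ends in the part containing $t$. Then
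\[
\opt_w(X)-\sum_{P\in\mathcal P}\opt_w(P)\ \ge\ \sum_t\sigma_t\ \ge\ 0.
\]
\item[(c)] For a flow as above and every order $\pi$ of $X$,
\[
\cost_w(\pi)-\cost_{w'}(\pi)=\sum_v\big(d(v)-s(v)\big)\pi(v).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), arcs from $S$ to $X\setminus S$ have length at most $|X|$, and the opposite arcs are free. For (b), restrict the optimal order to each part. An arc $(u,v)$ inside $P$ with $u<v$ now has length $|\{t\in P:u\le t<v\}|$, so the total cost falls by exactly $\sum_t\sigma_t$. For (c), sum the identity $w(S,X\setminus S)-w'(S,X\setminus S)=s(S)-d(S)$ over the prefixes $S$, and use $s(X)=d(X)$.
\end{proof}

\section{Proof via anchored sets}\label{sec:main}

\begin{theorem}[Main]\label{thm:main}
There is an absolute constant $C$ and a randomized polynomial-time algorithm that, given $G$, $w$ and an $\alpha$-oracle for $G$, returns an order of expected cost at most $C\alpha\opt_w(V)$.
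\end{theorem}

The algorithm is the following procedure {\sc Arrange}$(U,w)$, called with $U=V$. It returns at once if $|U|=1$.

\begin{enumerate}
\item Split $U$ recursively with the oracle, down to singletons. This gives an ordered binary tree. An internal node $X$ has the oracle's set $S$ as left child and $X\setminus S$ as right child. Let $\rho(X)$ be the ratio of this cut.

\item Choose an internal node $K$ that maximizes $\rho(K)|K|^3$. Put
\[
k=|K|,\qquad \rho=\rho(K),\qquad \phi=\rho/\alpha,\qquad \lambda=10^{-4}\phi k.
\]
The siblings of the nodes on the path from $U$ to $K$ partition $U\setminus K$. Order each of them recursively. The output is the concatenation, from left to right, of these orders and the order of $K$ found below.

\item If $k<10^4$, order $K$ optimally by exhaustive search and skip the remaining steps. Otherwise, the \emph{pieces} are the maximal descendants $X$ of $K$ that are singletons or have $\rho(X)>8000\rho$. They partition $K$ and are ordered from left to right.

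\item For each piece $X$, compute a maximum flow in the following network. The arcs inside $K$ have capacities $w$. A source is joined to each vertex of $X$ with capacity $\lambda/|X|$. Each vertex of $K$ is joined to a sink with capacity $\lambda/k$. Call $X$ \emph{anchored} if the flow has value at least $0.9\lambda$. Otherwise call it \emph{loose}, and let $T_X\subseteq K$ be the source side of a minimum cut.

\item \emph{First candidate.} Replace each loose piece $X$ by $X\cap T_X$ followed by $X\setminus T_X$, omitting empty sets. Call the resulting partition $\mathcal P$. Order its parts recursively under $w$, and concatenate.

\item \emph{Second candidate.} Pick a uniformly random vertex of $K$, and let $w'$ be the residual weights of the flow computed for its piece. Let $S$ be the union of the longest initial run of pieces with $|S|\le k/2$. Order $S$ and $K\setminus S$ recursively under $w'$, and concatenate.

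\item Order $K$ by the candidate with the smaller $\cost_w$.
\end{enumerate}

By the oracle's guarantee, $\Phi_w(K)\ge\phi$, and $\Phi_w(X)\ge\phi$ for every piece $X$ that is not a singleton. By the choice of $K$, every piece has at most $k/20$ vertices. In particular $|K\setminus S|\le0.55k$.

We first bound what one call adds to the costs of its subproblems.

\begin{lemma}\label{lem:overhead}
The concatenation in Step 2 adds at most $\rho k^2$. Each candidate has $\cost_w$ at most $8001\rho k^2$ plus the costs of its recursively computed orders, where these are measured under $w$ in Step 5 and under $w'$ in Step 6.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:basic}(a) throughout. Let $n_0>\dots>n_j=k$ be the sizes of the nodes on the path from $U$ to $K$. The $i$th node has ratio at most $\rho k^3/n_i^3$, and its smaller child has at most $n_i-n_{i+1}$ vertices. So Step 2 adds at most
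\[
\rho k^3\sum_{i<j}\frac{n_i-n_{i+1}}{n_i^2}\le\rho k^3\sum_{i<j}\Big(\frac1{n_{i+1}}-\frac1{n_i}\Big)\le\rho k^2.
\]

For the first candidate, consider a node in the subtree of $K$ that lies strictly above the pieces. If its children have sizes $a$ and $b$, it adds at most $8000\rho\min\{a,b\}(a+b)\le16000\rho ab$. Each pair of vertices is separated at most once, so $\sum ab\le k^2/2$. Splitting a loose piece $X$ adds at most $\lambda|X|$, because $w(T_X,K\setminus T_X)\le\lambda$. The total is at most $8000\rho k^2+\lambda k$.

For the second candidate, every arc from $S$ to $K\setminus S$ runs from the left child to the right child of a node in the subtree of $K$ that meets both sets. Such nodes form a chain strictly above the pieces, so the sizes of their smaller children sum to at most $k$. Hence $w(S,K\setminus S)\le8000\rho k$. The flow has value at most $\lambda$, so $w'(S,K\setminus S)\le8000\rho k+\lambda$. By Lemma~\ref{lem:basic}(c), returning from $w'$ to $w$ adds at most $\lambda k$. The total is at most $8000\rho k^2+2\lambda k$.
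\end{proof}

Next we show that a loose piece comes with a small set that is cheap to cut off.

\begin{lemma}\label{lem:loose}
If $X$ is loose and $T=T_X$, then
\[
|X\cap T|>|X|/10,\qquad w(T,K\setminus T)<10^{-4}\phi k,\qquad |T|<10^{-4}k.
\]
\end{lemma}

\begin{proof}
The capacity of the minimum cut is
\[
\lambda\frac{|X\setminus T|}{|X|}+w(T,K\setminus T)+\lambda\frac{|T|}{k}<0.9\lambda.
\]
This gives the first claim, and also $w(T,K\setminus T)<10^{-4}\phi(k-|T|)$. Since $\Phi_w(K)\ge\phi$, the latter rules out $|T|>k/2$. Therefore $\phi|T|\le w(T,K\setminus T)<10^{-4}\phi k$.
\end{proof}

The main lemma says that one of the candidates lowers the optimum. Put
\[
\Delta_1=\opt_w(K)-\sum_{P\in\mathcal P}\opt_w(P)\ge0,\qquad \Delta_2=\opt_w(K)-\opt_{w'}(K).
\]

\begin{lemma}\label{lem:progress}
If $k\ge10^4$, then $\E\max\{\Delta_1,\Delta_2\}\ge10^{-7}\phi k^2$, where the expectation is over the vertex picked in Step 6.
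\end{lemma}

\begin{proof}
Identify $K$ with $\{1,\dots,k\}$ by an optimal order, and define $\sigma_t$ from $\mathcal P$ as in Lemma~\ref{lem:basic}(b). Call a piece \emph{early} if at most a tenth of its vertices exceed $k/5$. The set $I=\{t:t\le k/10\}$ has at least $3k/40$ elements, so one of three cases holds.

\medskip\noindent\emph{Case 1: at least $k/40$ vertices of $I$ lie in loose pieces.}
By Lemma~\ref{lem:loose}, the sets $X\cap T_X$ together contain at least $k/400$ vertices. Let $t\in X\cap T_X$ be one of them, and let $Q=\{1,\dots,t\}\cup T_X$. An arc leaving $Q$ either leaves $T_X$, or has the form $(u,v)$ with $u\le t<v$ and $u\notin T_X$. Arcs of the second kind are counted in $\sigma_t$, since the part containing $t$ is a subset of $T_X$. The expansion of $K$ now gives
\[
\sigma_t\ \ge\ w(Q,K\setminus Q)-w(T_X,K\setminus T_X)\ \ge\ \phi\big(\min\{t,k-t\}-2\cdot10^{-4}k\big).
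\]
At most $k/800+1$ vertices have $\min\{t,k-t\}<k/1600$. So at least $k/800-1\ge k/1000$ vertices have $\sigma_t\ge4\cdot10^{-4}\phi k$. Hence $\Delta_1\ge4\cdot10^{-7}\phi k^2$.

\medskip\noindent\emph{Case 2: at least $k/40$ vertices of $I$ lie in pieces that are not early.}
Let $X$ be such a piece, and let $k/10\le t\le k/5$. At least $|X\cap I|$ vertices of $X$ are at most $t$, and more than $|X|/10$ exceed $t$. By the expansion of $X$, the arcs $(u,v)$ inside $X$ with $u\le t<v$ have weight at least $\phi|X\cap I|/10$. They are counted in $\sigma_t$ whenever $t\notin X$. This holds for at least $k/10-1-k/20\ge k/40$ values of $t$. Different pieces contain different arcs, so
\[
\Delta_1\ge\frac{k}{40}\cdot\frac{\phi}{10}\cdot\frac{k}{40}=\frac{\phi k^2}{16000}.
\]

\medskip\noindent\emph{Case 3: at least $k/40$ vertices of $I$ lie in early anchored pieces.}
With probability at least $1/40$, Step 6 picks such a piece $X$. The supplies of its flow are at most $\lambda/|X|$ on $X$ and zero elsewhere. As $X$ is early,
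\[
\sum_v s(v)\,v\le\lambda(k/5+k/10)=0.3\lambda k.
\]
The demands are at most $\lambda/k$ each, and they fall short of this by at most $0.1\lambda$ in total. So
\[
\sum_v d(v)\,v\ge\lambda k/2-0.1\lambda k=0.4\lambda k.
\]
By Lemma~\ref{lem:basic}(c), $\Delta_2\ge0.1\lambda k$. For the other choices of the piece we use $\Delta_1\ge0$. The expectation is at least $\lambda k/400=2.5\cdot10^{-7}\phi k^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C=10^{11}$. We show by induction on $|U|$, for all weights $w$, that {\sc Arrange}$(U,w)$ has expected cost at most $C\alpha\opt_w(U)$. Condition on the tree of Step 1, and let $\pi_K$ be the order chosen for $K$. It suffices to prove
\begin{equation}\label{eq:goal}
\rho k^2+\E\cost_w(\pi_K)\le C\alpha\opt_w(K).
\end{equation}
Indeed, $\rho k^2$ covers the concatenation in Step 2, and the induction hypothesis covers the siblings. By Lemma~\ref{lem:basic}(b), the optima of $K$ and the siblings sum to at most $\opt_w(U)$.

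If $k<10^4$, then $\pi_K$ is optimal and $\opt_w(K)\ge\phi(k-1)\ge\phi k/2$. Thus $\rho k^2\le2\cdot10^4\alpha\opt_w(K)$, and \eqref{eq:goal} follows.

Otherwise, condition also on the vertex picked in Step 6. We have $\opt_{w'}(S)+\opt_{w'}(K\setminus S)\le\opt_{w'}(K)$. So, by Lemma~\ref{lem:overhead} and induction, candidate $i$ has expected cost at most
\[
8001\rho k^2+C\alpha\big(\opt_w(K)-\Delta_i\big).
\]
The better candidate obeys both bounds. Now average over the vertex. By Lemma~\ref{lem:progress}, $C\alpha\,\E\max\{\Delta_1,\Delta_2\}\ge10^4\rho k^2$, which gives \eqref{eq:goal}.

It remains to bound the running time. We claim that a call on $m$ vertices causes at most $m^2$ calls, counting itself. By induction the siblings cause at most $(m-k)^2$ calls, Step 5 at most $k^2/20$, and Step 6 at most $0.55k^2$. Since $k\ge2$, we have $1+(m-k)^2+0.6k^2\le m^2$. Each call uses at most $n$ oracle queries and $n$ maximum flows. Passing to residual weights preserves $w(u,v)+w(v,u)$ and multiplies the common denominator by at most a polynomial in $n$ and $\alpha$. So all numbers have polynomial length.
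\end{proof}

\paragraph{Consequences for general graphs.}
Two other problems are usually treated together with MLA~\cite{RR,CHKR}. In unit-time {\sc storage-time product} we seek a topological order of a weighted acyclic digraph with least total weighted arc length. In {\sc interval completion} we seek an interval supergraph with the fewest edges in total.

\begin{corollary}\label{cor:general}
MLA, unit-time {\sc storage-time product} and {\sc interval completion} have randomized polynomial-time $O(\sqrt{\log n})$-approximations.
\end{corollary}

\begin{proof}
Combine Theorems~\ref{thm:acmm} and~\ref{thm:main}, repeating each oracle query so that with high probability none fails. Markov's inequality and independent runs turn the bound in expectation into one that holds with high probability.

We can force $a$ to precede $b$ by adding an arc $(b,a)$ of sufficiently large weight. This handles storage-time product without changing the underlying graph.

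For interval completion, discard isolated vertices. Replace each $v$ by $v^-$ and $v^+$, with an arc $(v^-,v^+)$ of weight $1$. Force $u^-$ to precede $v^+$ whenever $u=v$ or $uv\in E$. The feasible orders are the interval models, with distinct endpoints, of supergraphs $H$ of $G$. For two intersecting intervals, exactly two of the four endpoints lie inside the other interval. So the order costs $n+2|E(H)|$, which is between $2|E(H)|$ and $4|E(H)|$.
\end{proof}

\section{Planar Graphs}\label{sec:planar}

\begin{theorem}\label{thm:planar}
On planar graphs, MLA and unit-time {\sc storage-time product} have randomized polynomial-time $O(1)$-approximations.
\end{theorem}

This follows from Theorem~\ref{thm:main} and the next lemma. The lemma is the method of Park and Phillips~\cite{PP}; we include a proof to show that directions do no harm.

\begin{lemma}
Planar graphs have a polynomial-time $1$-oracle.
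\end{lemma}

\begin{proof}
Let $m=|X|$. If $G[X]$ is disconnected, return a component. Otherwise embed it in the plane, and identify each arc with the dual arc that crosses it from left to right. We use two standard facts. The arcs leaving a set $S$ decompose into simple directed cycles of the dual. Conversely, a simple directed cycle of the dual is either an arc followed by its reverse, or the set of arcs leaving some $S$.

Send one unit from every vertex to the root of a spanning tree, and let $g(u,v)=-g(v,u)$ be the net amount on each arc. Every vertex has net outflow $1$ modulo $m$. So the arcs leaving $S$ have total $g$-value $|S|$ modulo $m$. Let $\|z\|$ be the distance from $z$ to $m\mathbb Z$. Define the ratio of a multiset $W$ of arcs as $w(W)/\|g(W)\|$, or $\infty$ if the denominator is zero. For the arcs leaving $S$, this is the ratio of $S$.

As $w$ is additive and $\|\cdot\|$ is subadditive, a union of simple cycles contains one whose ratio is no larger. An arc followed by its reverse has ratio $\infty$. Hence $\Phi_w(X)$ is the least ratio of a closed dual walk, and an optimal walk yields an optimal set. We find such a walk by shortest paths on the pairs (face, $g$-value modulo $m$).
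\end{proof}

\section{An Approximation Scheme for Minor-free Graphs}\label{sec:scheme}

In this section $G$ is undirected, with positive edge weights $c_e$.

\begin{theorem}\label{thm:scheme}
For every $h$ and $\eps\in(0,1)$, MLA on $K_h$-minor-free graphs has a $(1+\eps)$-approximation running in time $n^{O_h(\eps^{-3}\log^5n)}$, plus a polynomial in the input length.
\end{theorem}

We may assume that $G$ is connected, and that $\eps\ge1/n$, since otherwise exhaustive search is fast enough. Replacing $c_e$ by $\lceil n^3c_e/(\eps c_{\max})\rceil$ loses a factor of at most $1+\eps$, because the optimum is at least $c_{\max}$. So the weights are polynomially bounded integers. Put $L=\lceil\log_{3/2}n\rceil$.

As in the flow-based algorithm of~\cite{AGS}, we work with a better-behaved graph that can be routed in $G$.

\begin{definition}[Host]
A \emph{host} has a set of \emph{tokens}, consisting of $V$ and some \emph{portals}. Every token has a location in $V$, and a vertex is its own location. Each edge $uv$ is replaced by a path from $u$ to $v$ through portals. The edges of this path, called \emph{links}, have weight $c_{uv}$. Each link is routed on a path of $G$ between the locations of its ends. The \emph{load} $f_e$ is the total weight routed through $e$.

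A host also has a binary tree of depth at most $L$. A node $t$ has a token set $T_t$, a \emph{boundary} $A_t\subseteq T_t$ consisting of portals, and a set $E_t$ of links inside $T_t$. The root has all tokens, all links and an empty boundary. The children $s,s'$ of $t$ satisfy
\[
T_t=T_s\cup T_{s'},\qquad E_t=E_s\sqcup E_{s'},\qquad A_t\subseteq A_s=A_{s'}=T_s\cap T_{s'}.
\]
The tokens of $T_t\setminus A_t$ are \emph{interior} to $t$, and a leaf has just one. The \emph{width} is $\max_t|A_t|$.
\end{definition}

It follows that an interior token of $t$ meets only links of $E_t$, and belongs to no other node of the same depth. A \emph{layout} is a linear order of tokens. A link whose end $a$ precedes its end $b$ has as length the number of vertices of $V$ in $(a,b]$. The cost of a layout is the total weighted length of the links.

\begin{theorem}\label{thm:hosts}
In polynomial time one can compute hosts of width $O_h(\eps^{-2}\log^3n)$, and a distribution on them, such that $\E f_e\le(1+5\eps)c_e$ for every edge $e$.
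\end{theorem}

\begin{theorem}\label{thm:dp}
For a host of polynomial size and width $W\ge1$, a $(1+\eps)$-approximate layout can be found in time $n^{O(W\eps^{-1}\log^2n)}$.
\end{theorem}

Theorem~\ref{thm:hosts} is proved in Appendix~\ref{app}. We do not claim it as new in substance. It combines the duality of R\"acke~\cite{Rac,AF} with a low-treewidth embedding of the kind introduced in~\cite{CLPP}, for which Le~\cite{Le} recently obtained the optimal width. We give a direct proof because we need explicit routings.

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
By the triangle inequality, the arrangement of $G$ induced by a layout costs no more than the layout. Conversely, take an optimal arrangement $\pi$ and put each portal just after its location. This layout costs at most $\sum_{uv\in E}f_{uv}|\pi(u)-\pi(v)|$. For some host this is at most $1+5\eps$ times the optimum. Apply Theorem~\ref{thm:dp} to every host, keep the best arrangement, and rescale $\eps$.
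\end{proof}

\subsection{Signatures of Layouts}

We summarize a layout by approximate convex hulls of its cut values. Exact hulls play a similar role in classical sequencing algorithms~\cite{AH,Sid}.

Put $\delta=\eps/(2L+2)$, and let $\tau$ be a layout of $T_t$. For $0\le j\le|T_t|$, \emph{slot} $j$ lies after the first $j$ tokens. Let $x_j$ be the number of vertices of $V$ before it, and let $y_j$ be the weight of the links of $E_t$ that cross it. The boundary tokens divide the slots into $|A_t|+1$ intervals, called \emph{gaps}.

In each gap, take the lower convex envelope of the points $(x_j,y_j)$, and choose one slot for each of its vertices. Classify these slots by $\lfloor\log_{1+\delta}y_j\rfloor$, with a separate class for $y_j=0$. \emph{Mark} the first and last slot of every maximal run of one class. By convexity each class has at most two runs. So the number of marked slots, over all gaps, is at most some $p=O(W\delta^{-1}\log n)$.

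Let $\psi$ be the piecewise linear function through the marked points of a gap. It equals the envelope between runs, and is within a factor $1+\delta$ of it on each run. Thus every slot of the gap satisfies
\begin{equation}\label{eq:hull}
\psi(x_j)\le(1+\delta)y_j.
\end{equation}

The \emph{signature} of $\tau$ consists of the order of $A_t$ and the marked points of each gap. There are $n^{O(p)}$ signatures. The boundary tokens and marked slots cut the interior tokens into $O(p)$ intervals, called \emph{blocks}.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $\Pi$ be a layout of the host, with restriction $\tau$ to $T_t$. Let $\tau'$ be a layout of $T_t$ with the same signature and no greater cost on $E_t$. There is a random layout $\Pi'$ such that:
\begin{enumerate}
\item[(a)] $\Pi'$ agrees with $\tau'$ on $T_t$, and with $\Pi$ on the tokens not interior to $t$;
\item[(b)] each block of $\tau'$ is contiguous in $\Pi'$, as is each set disjoint from $T_t$ that was contiguous in $\Pi$;
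\item[(c)] each link outside $E_t$ keeps its length in expectation;
\item[(d)] the expected cost of $E_t$ in $\Pi'$ is at most $1+\delta$ times its cost in $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
A token $a\notin T_t$ sits in some slot $j(a)$ of $\tau$; put $x(a)=x_{j(a)}$. We move it to a marked slot in the corresponding gap of $\tau'$. Draw a single uniform $\theta\in[0,1)$. If $x(a)$ is the first coordinate of a marked slot, use that slot. Otherwise $x(a)$ lies between consecutive marked coordinates $\xi<\xi'$. Use the slot of $\xi'$ if $\theta<(x(a)-\xi)/(\xi'-\xi)$, and that of $\xi$ if not. Tokens sent to one slot keep their order.

The rule is monotone and depends only on $j(a)$, which gives (a) and (b). It preserves $x(a)$ in expectation. For a boundary token $a$, let $x(a)$ be the number of vertices of $V\cap T_t$ before it. This is fixed by the signature. A link outside $E_t$, with $a$ before $b$, has length $x(b)-x(a)$ plus the number of vertices of $V\setminus T_t$ in $(a,b]$. This proves (c).

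Finally, the cost of $E_t$ in $\Pi$ is its cost in $\tau$ plus $\sum_{a\in V\setminus T_t}y_{j(a)}$. In $\Pi'$, the term of $a$ has expectation $\psi(x(a))$. Now (d) follows from \eqref{eq:hull}.
\end{proof}

\subsection{The Dynamic Program}

\begin{proof}[Proof of Theorem~\ref{thm:dp}]
We work upwards in the tree. At a leaf, every layout is \emph{admissible}. At an internal node, a layout is admissible if it restricts to stored layouts of both children and keeps all their blocks contiguous. At each node we store a cheapest admissible layout for each signature that occurs. Two stored layouts can be combined in $p^{O(p)}$ ways, so this takes time $n^{O(p)}$. We output the cheapest layout stored at the root.

For the analysis, start with an optimal layout and process the depths from the bottom up. Suppose its restrictions to the nodes of the current depth are admissible. At each of these nodes in turn, use Lemma~\ref{lem:exchange} to substitute the stored layout with the same signature. By (a) and (b), an exchange does not disturb the restrictions or the contiguous blocks of the other nodes of this depth. So afterwards the restrictions one level higher are admissible.

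The sets $E_t$ at one depth are disjoint. By (c) and (d), each depth multiplies the expected cost by at most $1+\delta$. We end with a layout stored at the root, and $(1+\delta)^{L+1}\le1+\eps$.
\end{proof}

\section{Conclusions}

Up to a constant factor, linear arrangement is no harder to approximate than {\sc directed sparsest cut}, and this holds on every class of graphs closed under induced subgraphs. We do not know whether an undirected oracle would suffice for undirected MLA, or whether the random choice in Step 6 can be avoided in polynomial time.

Our approximation scheme is only quasi-polynomial. It suggests the following.

\medskip\noindent{\bf Conjecture:} \emph{MLA has a polynomial-time approximation scheme on planar graphs.}

\begin{thebibliography}{99}\small
\bibitem{AH} D. Adolphson and T. C. Hu. Optimal linear ordering. \emph{SIAM J. Appl. Math.}, 1973.
\bibitem{ACMM} A. Agarwal, M. Charikar, K. Makarychev and Y. Makarychev. $O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF Deletion, and directed cut problems. In \emph{STOC}, 2005.
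\bibitem{AST} N. Alon, P. Seymour and R. Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.}, 1990.
\bibitem{AF} R. Andersen and U. Feige. Interchanging distance and capacity in probabilistic mappings. arXiv:0907.3631, 2009.
\bibitem{AL} R. Andersen and K. Lang. An algorithm for improving graph partitions. In \emph{SODA}, 2008.
\bibitem{AGS} S. Arora, R. Ge and A. K. Sinop. Towards a better approximation for sparsest cut? In \emph{FOCS}, 2013.
\bibitem{AK} S. Arora and S. Kale. A combinatorial, primal-dual approach to semidefinite programs. In \emph{STOC}, 2007.
\bibitem{ARV} S. Arora, S. Rao and U. Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM}, 2009.
\bibitem{BE} R. Bar-Yehuda and S. Even. A local-ratio theorem for approximating the weighted vertex cover problem. \emph{Ann. Discrete Math.}, 1985.
\bibitem{Bon} \'E. Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.
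\bibitem{CDG} T.-H. H. Chan, M. Dinitz and A. Gupta. Spanners with slack. In \emph{ESA}, 2006.
\bibitem{CC} M. Charikar and V. Chatziafratis. Approximate hierarchical clustering via sparsest cut and spreading metrics. In \emph{SODA}, 2017.
\bibitem{CHKR} M. Charikar, M. Hajiaghayi, H. Karloff and S. Rao. $\ell_2^2$ spreading metrics for vertex ordering problems. In \emph{SODA}, 2006.
\bibitem{CLPP} V. Cohen-Addad, H. Le, Ma. Pilipczuk and Mi. Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth with expected multiplicative distortion arbitrarily close to 1. In \emph{FOCS}, 2023.
\bibitem{ENRS} G. Even, J. Naor, S. Rao and B. Schieber. Divide-and-conquer approximation algorithms via spreading metrics. \emph{J. ACM}, 2000.
\bibitem{FL} U. Feige and J. R. Lee. An improved approximation ratio for the minimum linear arrangement problem. \emph{Inform. Process. Lett.}, 2007.
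\bibitem{KPR} P. Klein, S. Plotkin and S. Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{STOC}, 1993.
\bibitem{Le} H. Le. Planar graphs embed into graphs with treewidth $O(\log n/\eps)$. arXiv:2611.31072, 2026.
\bibitem{LR} T. Leighton and S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM}, 1999.
\bibitem{PP} J. Park and C. Phillips. Finding minimum-quotient cuts in planar graphs. In \emph{STOC}, 1993.
\bibitem{Rac} H. R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. In \emph{STOC}, 2008.
\bibitem{RR} S. Rao and A. Richa. New approximation techniques for some linear ordering problems. \emph{SIAM J. Comput.}, 2004. Preliminary version in \emph{SODA}, 1998.
\bibitem{Sid} J. Sidney. Decomposition algorithms for single-machine sequencing with precedence relations and deferral costs. \emph{Oper. Res.}, 1975.
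\end{thebibliography}

\appendix
\section{Constructing Hosts}\label{app}

\subsection{Two Tools}

\begin{theorem}[\cite{KPR}]\label{thm:kpr}
Given a $K_h$-minor-free graph with edge weights $b$, edge lengths $\ell$ and $\Delta>0$, one can find in polynomial time a set of edges of weight $O_h(\sum_eb_e\ell_e/\Delta)$ whose removal disconnects all pairs at distance more than $\Delta$.
\end{theorem}

The second tool is the separator theorem of Alon, Seymour and Thomas~\cite{AST}. We repeat their argument with vertex costs.

\begin{lemma}\label{lem:ast}
Let $\Gamma$ be $K_h$-minor-free, with vertex costs in $[0,1]$ of total at most $q^2$, where $q$ is a positive integer. Let its vertices also have nonnegative masses of total at most $1$. In polynomial time one can find a set of cost at most $h^2q$ whose removal leaves no component of mass more than $1/2$.
\end{lemma}

\begin{proof}
Call a set \emph{heavy} if its mass exceeds $1/2$. We may assume that $\Gamma$ has a heavy component. We maintain disjoint, connected, pairwise adjacent sets $C_1,\dots,C_m$, initially none, and a heavy component $F$ of $\Gamma-\bigcup C_i$. The invariant is that each $C_i\cap N(F)$ costs at most $hq$.

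In each round, first discard the sets $C_i$ with no neighbor in $F$. Then $m\le h-2$. Let $A_i\subseteq F$ be the neighbors of $C_i$. Let $g_i(v)$ be the least length of a walk in $F$ that visits $A_1,\dots,A_i$ in order and ends at $v$. Choose $P\subseteq F$ as follows.
\begin{enumerate}
\item If $m=0$ or $\min g_m<q$, let $P$ be a nonempty connected set of at most $q$ vertices meeting every $A_i$.
\item Otherwise let $P$ be the cheapest of the sets $P_j=\{v:g_i(v)=j\text{ for some }i\}$, $0\le j<q$. Each vertex is in at most $m$ of them, so $P$ costs at most $hq$.
\end{enumerate}
If $F-P$ has no heavy component, output $N(F)\cup P$. Otherwise let $F'$ be that component. In case 1, add $P$ as $C_{m+1}$ and replace $F$ by $F'$.

In case 2, with $P=P_j$, each $g_i$ is below $j$ on all of $F'$ or above $j$ on all of $F'$. If $F'$ met every $A_i$, induction on $i$ would give $g_m<j$ on $F'$, which is false. So $F'$ misses some $A_i$. Enlarge $C_i$ to its component in $\Gamma-F'-\bigcup_{i'\ne i}C_{i'}$; this absorbs $A_i$. The new $F$ is the component of $\Gamma-\bigcup C_{i'}$ containing $F'$. A vertex of the new $C_i$ that is adjacent to the new $F$ must be adjacent to $F'$, and hence lies in $P$. So the invariant holds. In both cases $F$ shrinks.
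\end{proof}

\subsection{One Split}

\begin{lemma}\label{lem:split}
Let $G$ be connected and $K_h$-minor-free, with positive lengths $\ell$ and nonnegative loads $f$. Let $R\subseteq V$ with $|R|\ge2$, and let $\eta\in(0,1)$. In polynomial time one can find a set $Y$ of $O_h(\eta^{-2})$ vertices and a $2$-coloring of $V$, with at most $2|R|/3$ vertices of $R$ in each color, such that
\[
\sum_{uv\text{ bichromatic}}f_{uv}\min\{r(u),r(v)\}\le\eta\sum_ef_e\ell_e.
\]
Here $r(v)$ is the distance from $v$ to $Y$.
\end{lemma}

\begin{proof}
If $f=0$, replace it by any positive load. Scale $f$ so that $\sum f_e\ell_e=N$, a sufficiently large multiple of $\eta^{-2}$ depending on $h$. Define a measure of total $3N$ by
\[
\mu(v)=\sum_{e\ni v}f_e\ell_e+N\cdot 1_R(v)/|R|.
\]
We take $Y$ to be a density net~\cite{CDG}. For each vertex, consider the smallest closed ball around it with measure at least $1$. Scan these balls by increasing radius, keep those disjoint from all balls kept earlier, and let $Y$ be their centers. Then $|Y|\le3N$. Also $r(v)$ is at most twice the radius of the ball of $v$, so $\mu(B(v,r(v)/4))<1$ for $v\notin Y$.

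Put $b_{uv}=f_{uv}\min\{r(u),r(v)\}$ and
\[
\price(Q)=b(Q,V\setminus Q)+N|Q\cap R|/|R|.
\]
The price is subadditive, and edges meeting $Y$ have $b_e=0$. Apply Theorem~\ref{thm:kpr} to $G-Y$ with weights $b$, lengths $\ell_{uv}/\max\{r(u),r(v)\}$ and $\Delta=1/9$. The resulting components, or \emph{clusters}, have total price $O_h(N)$.

Fix a cluster $Q$ and $v\in Q$. A path from $v$ of new length at most $1/9$ has original length $\Lambda\le(r(v)+\Lambda)/9$. Hence $Q\subseteq B(v,r(v)/8)$. Consider a ball around $v$ with radius uniform in $[r(v)/8,r(v)/4]$. It can only cut edges $e$ that meet $B(v,r(v)/4)$. Such an edge has $b_e\le\frac54r(v)f_e$, and is cut with probability at most $8\ell_e/r(v)$. So some ball containing $Q$ has price at most $10\mu(B(v,r(v)/4))<10$. Let $\widehat Q$ be the cheaper of this ball and $Q$.

Contract the clusters in $G-Y$. Apply Lemma~\ref{lem:ast} with costs $\price(\widehat Q)/10$ and masses $|Q\cap R|/|R|$. Let $D$ be the union of the sets $\widehat Q$ over the separator. Then $\price(D)=O_h(\sqrt N)\le\eta N/2$.

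Partition $V$ into $D$, the single vertices of $Y$, and the components of $G-Y-D$. Each part contains at most half of $R$. So the parts can be grouped into two colors with at most two thirds of $R$ each. Every bichromatic edge meets $Y$ or leaves $D$, so these edges have $b$-weight at most $\eta N$.
\end{proof}

\subsection{Final Proof}

\begin{proof}[Proof of Theorem~\ref{thm:hosts}]
We first build, for any positive lengths $\ell$, one host with
\begin{equation}\label{eq:volume}
\sum_ef_e\ell_e\le(1+\eps)\sum_ec_e\ell_e.
\end{equation}
Links are routed on shortest paths. A node $t$ receives a set $R_t\subseteq V$, a boundary $A_t$, and links on $R_t\cup A_t$. The root receives $V$, $\emptyset$ and $E$. If $|R_t|=1$, then $t$ is a leaf.

Otherwise apply Lemma~\ref{lem:split} to $R_t$ and the load of these links, with $\eta=\eps/(4L)$. Create a new portal at each vertex of $Y$. There is one child for each color. It receives the vertices of $R_t$ of that color, and its boundary is $A_t$ together with the new portals. Color the old tokens by their locations. A monochromatic link goes to the child of its color. A bichromatic link is split at the new portal that gives the shortest detour, and each half goes to the child of its old end. In the end, $T_t$ and $E_t$ collect the tokens and links of the leaves below $t$.

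The route of a bichromatic link contains a bichromatic edge $uv$, so its detour is at most $2\min\{r(u),r(v)\}$. Each level therefore multiplies $\sum f_e\ell_e$ by at most $1+2\eta$, and $(1+2\eta)^L\le1+\eps$. The width is $O_h(L\eta^{-2})$, and there are at most $2^L|E|$ links. This proves \eqref{eq:volume}.

Now use multiplicative weights, as in~\cite{Rac,AF}. Let $m=|E|$ and start with $p_e=1$. In each round, build a host for the lengths $\ell_e=p_e/c_e$. Give it the coefficient $a=1/\max\{1,\max_ef_e/c_e\}$, and multiply each $p_e$ by $1+\eps af_e/c_e$. Write $A=\sum a$ and $F_e=\sum af_e/c_e$, with sums over the rounds. Stop once $A\ge\eps^{-2}\ln(2m)$. By \eqref{eq:volume},
\[
(1+\eps)^{F_e}\le p_e\le m\exp\big(\eps(1+\eps)A\big).
\]
Since $\ln(1+\eps)\ge\eps(1-\eps/2)$, this gives $F_e\le(1+2\eps)A/(1-\eps/2)\le(1+5\eps)A$. The probabilities $a/A$ form the required distribution. Each round increases $A$ or some $F_e$ by $1$, so there are $O(m\eps^{-2}\log(2m))$ rounds.
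\end{proof}

\end{document}
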